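\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[body={17cm,21cm}]{geometry}
\usepackage{amssymb,esint}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{rem}[equation]{Remark}

\def\Hess{{\rm Hess}\,}
\def\Ric{{\rm Ric}}
\def\tr{{\rm tr}\,}
\def\pr{{\rm pr}}
\def\dist{{\rm dist}}
\def\vol{{\rm vol}}
\def\bt{\mathbf{t}}
\def\cC{\mathcal{C}}
\def\cI{\mathcal{I}}
\def\cT{\mathcal{T}}
\def\cO{\mathcal{O}}
\def\sP{\mathsf{P}}
\def\fe{\mathfrak{e}}
\def\hm{\widehat{m}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}

\begin{document}

\title[The tangent cone at infinity]
{The tangent cone at infinity of K\"ahler-Einstein metrics with cusp singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
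We determine the large scale geometry of the K\"ahler-Einstein metric of an arbitrary
log canonical pair with ample log canonical divisor. The tangent cone at infinity exists,
and it is isometric to an explicit piecewise Euclidean cone built from the log canonical
centers. We also compute the exact rate of volume decay and the rates of collapse in the
cusps. The lower bound for distances comes from a sharp inequality for collapsing under
a lower Ricci bound.
\end{abstract}

\section{Introduction}

Canonical metrics on singular varieties bring together degenerate Monge-Amp\`ere
equations, spaces with Ricci curvature bounded below, and the minimal model program.
Kobayashi \cite{Kb} and Tian-Yau \cite{TY} constructed complete K\"ahler-Einstein metrics
on complements of divisors, and Berman-Guenancia \cite{BG} extended the construction to
log canonical (lc) pairs. Building on Song \cite{So} and on the continuity method of
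La Nave-Tian \cite{NT}, Y. Li \cite{Li} asked for a description of the metric completion
of these metrics. He identified its topology for a projective manifold $\overline M$ with a
smooth hypersurface $D$ such that $K_{\overline M}+D$ is big and semi-ample.

We work in the following setting. Let $(X,\Delta)$ be a projective lc pair of dimension $n$,
where $\Delta$ is an effective $\mathbb Q$-divisor. Let $\theta$ be a K\"ahler form in an
ample class, and let $\vartheta\geq0$ be a smooth form in $[\theta]-c_1(K_X+\Delta)$.
By \cite{BG} there is a unique current $\omega=\theta+dd^c\varphi$ of full mass with
\begin{equation}\label{eKE}
\omega^n=e^\varphi\mu,\qquad \Ric(\omega)=-\omega+\vartheta+[\Delta],
\end{equation}
where $\mu$ is an adapted measure of the pair. It is smooth on
$X^\circ=X_{\rm reg}\setminus{\rm Supp}\,\Delta$. The main case is $\vartheta=0$, which is
the K\"ahler-Einstein metric. Up to scaling, the solutions of the continuity equation
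$(1+s)\omega=\omega_0-s(\Ric(\omega)-[\Delta])$ are also of this form. After work of Song
\cite{So2} and Guo-Song-Sturm \cite{GSS}, the topology of the completion is now known in
general (Theorem 1.1 of \cite{FS}).

\begin{thm}[Fu-Song]\label{tFS}
The metric completion $(M,d,m)$ of $(X^\circ,\omega)$, with its Riemannian measure, is an
${\rm RCD}(-1,2n)$ space homeomorphic to the klt locus of $(X,\Delta)$.
\end{thm}

So the non-klt locus lies at infinity, and the next problem is to describe the metric
there. When $X$ is locally symmetric, reduction theory shows that the tangent cone at
infinity is the Euclidean cone over a quotient of the Tits building
\cite{Ha,JM,Le}. Precise asymptotics are also known for cusps over smooth Calabi-Yau
manifolds \cite{DFS,FHJ,CS}. For general lc singularities there are lower bounds for
$\varphi$ \cite{DGG,Ta}, and upper bounds under assumptions on a resolution \cite{Ta}.
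The curvature can be unbounded, and no model metric is available. In this article we find
the tangent cone at infinity for every pair. We assume that $(X,\Delta)$ is not klt, since
otherwise $M$ is compact.

Take a crepant dlt model of $(X,\Delta)$ and a log resolution $Y$ of it which is an
isomorphism at the generic point of each lc center. Let $\pi:Y\to X$ be the induced map and
write
$$K_Y+D+E=\pi^*(K_X+\Delta),$$
where $D=\sum D_a$ is reduced and $E$ has coefficients less than $1$. A \emph{stratum} $S$
is a component of an intersection $\bigcap_{a\in J(S)}D_a$. The images $Z=\pi(S)$ are the lc
centers. Let $c(Z)$ be the codimension of $Z$, and let $\nu(Z)$ be the largest codimension
of a stratum whose image contains $Z$. Thus $1\leq\nu(Z)\leq c(Z)$. Define
$v_Z=(\alpha,\gamma)\in\{0,1\}^n\times\{0,1\}^n$ by
$$\alpha_b=1\iff\dim Z<b,\qquad \gamma_l=1\iff\nu(Z)\geq l .$$
On $\R^n\times\R^n$ we use the norm $\|(\alpha,\gamma)\|^2=\frac12(|\alpha|^2+|\gamma|^2)$,
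and $|\cdot|_1$ is the sum of the coordinates.

Let $\Sigma$ be the cone over the dual complex of $D$. It has one orthant
$\R_{\geq0}^{J(S)}$ for each stratum. Let $e_S$ be the sum of the basis vectors of this
orthant. Each $\xi\in\Sigma$ is uniquely $\sum s_ie_{S_i}$ with $s_i>0$ and
$S_1\supsetneq\dots\supsetneq S_k$. We put
$$\bt(\xi)=\sum_i s_iv_{\pi(S_i)}\in\R^{2n}.$$
Let $\cC$ be obtained from $\Sigma$ by collapsing each connected component of each fibre of
$\bt$ to a point. Since $\bt$ is simplicial for the barycentric subdivision, $\cC$ is a
finite complex of simplicial cones, and $\bt$ is injective on each of them. We give $\cC$
the length metric for which $\bt$ is an isometry on each cone. Explicitly, each cone belongs
to a chain $Z_1\supsetneq\dots\supsetneq Z_k$ of lc centers. It is the chamber
$\lambda_1\geq\dots\geq\lambda_k\geq0$ with the metric
$$\frac12\sum_i(n_i-n_{i-1})\,d\lambda_i^2,\qquad n_i=c(Z_i)+\nu(Z_i),\quad n_0=0 .$$
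A chain may carry several chambers, because lc centers may have several branches.
Fix a point $o\in M$. Our main result is the following.

\begin{thm}\label{t1}
As $R\to\infty$, the spaces $(M,R^{-1}d,o)$ converge to $(\cC,0)$ in the pointed
Gromov-Hausdorff topology.
\end{thm}

The next result describes the collapse. Let $V_b$ be the union of the lc centers of
dimension less than $b$, and let $V_{n+l}$ be the union of those with $\nu\geq l$, for
$1\leq b,l\leq n$. In particular $V_n$ is the non-klt locus. Using the distance of a
projective embedding, put
$$t_j(y)=\log\big(2+|\log\dist(y,V_j)|\big),\qquad t=(t_1,\dots,t_{2n}),$$
with $t_j=1$ if $V_j$ is empty.

\begin{thm}\label{t2}
Let $x_i\in M$ and $R_i=d(o,x_i)\to\infty$. After passing to a subsequence there is
$(\alpha,\gamma)\in\bt(\cC)$ of norm $1$ with the following properties.
\begin{enumerate}
\item $R_i^{-1}\log m(B(x_i,1))\to-|\alpha|_1$.
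\item $t/R_i\to(\alpha,\gamma)$ and $\varphi/R_i\to-|\alpha|_1-|\gamma|_1$, in normalized
measure on $B(x_i,1)$.
\item There are permutations $\sigma=\sigma_{i,y}$ such that for each $\lambda>0$, in
normalized measure on $B(x_i,1)$,
$$\frac1{R_i}\log m\big(B(y,e^{-\lambda R_i})\big)
+\sum_{b,\pm}\max\Big(\lambda,\frac{\alpha_b\pm\gamma_{\sigma(b)}}2\Big)\to0 .$$
\end{enumerate}
\end{thm}

Thus $d(o,y)\sim\|t(y)\|$ at most points of every far away unit ball. The $2n$ exponents
$\frac12(\alpha_b\pm\gamma_{\sigma(b)})$ play the role of the restricted roots of a
Hermitian symmetric space.

\begin{cor}\label{c1}
We have $m(M\setminus B(o,R))=e^{-(\kappa+o(1))R}$, where
$$\kappa=\min_Z\ c(Z)\sqrt{\frac2{c(Z)+\nu(Z)}}$$
and $Z$ runs over the lc centers. In particular $1\leq\kappa\leq n\sqrt{2/(n+1)}$.
\end{cor}

For cusps over Calabi-Yau manifolds the exponent $n\sqrt{2/(n+1)}$ agrees with Theorem C of
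\cite{CS}. In the situation of \cite{Li} we may take $Y=\overline M$, and we obtain the
following.

\begin{cor}
Let $D$ be a smooth hypersurface in a projective manifold $\overline M$ with
$K_{\overline M}+D$ big and semi-ample. The tangent cone at infinity of the
K\"ahler-Einstein metric consists of one ray for each component of $D$. If the image of a
component in the lc model has codimension $c$, the volume of unit balls decays along its
ray with exponent $c\sqrt{2/(c+1)}$.
\end{cor}

\begin{rem}
The cone $\cC$ does not depend on $\theta$ or $\vartheta$. Our error terms are $o(R)$, and
we do not prove that they are bounded. From Theorem \ref{tFS} we use only the RCD property.
\end{rem}

In Section 3 we find the leading term of $\varphi$. By convexity this gives the sharp upper
bound for distances. The lower bound is the main difficulty, since a Schwarz lemma loses a
constant. We obtain it from Theorem \ref{tR}, which says that under $\Ric\geq-1$ the
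logarithms of the collapsing scales move with Euclidean speed at most one. In the presence of
a group of isometries, bounds of this kind are used by B\"ohm-Lafuente \cite{BL}.
Theorem \ref{tR} needs no symmetry and no bound on sectional curvature. In Section 5 we
compute the scales, and the identity
$\sum_\pm\frac14(\alpha\pm\gamma)^2=\frac12(\alpha^2+\gamma^2)$ makes the two bounds agree.

\section{Preliminaries}

This section fixes notation and collects the tools. We write
$dd^c=\sqrt{-1}\partial\bar\partial$, and $\triangle$ is the Riemannian Laplacian. The
letters $C,c$ are positive constants, and $R$ is a large parameter. The notation
$a\preceq b$ means $a\leq e^{o(R)}b$. A family of subsets is \emph{negligible} if its
relative measure is $O(e^{-NR})$ for every $N$.

\subsection{Analysis on RCD spaces}
An ${\rm RCD}(-1,N)$ space satisfies the Bishop-Gromov inequality and the Bochner inequality
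with Hessian term \cite{Gi}. It satisfies the $(1,1)$-Poincar\'e inequality with constant
$Cre^{Cr}$ on balls of radius $r$ \cite{Ra}. Let $\sP_s$ be the heat semigroup and $p_s$ its
kernel. By \cite{JLZ}, for every $\epsilon>0$,
\begin{equation}\label{eG}
C^{-1}e^{-\frac{d(x,y)^2}{(4-\epsilon)s}-Cs}\leq m(B(x,\sqrt s))\,p_s(x,y)
\leq Ce^{-\frac{d(x,y)^2}{(4+\epsilon)s}+Cs}.
\end{equation}
The upper bound also holds for $\sqrt s|\nabla p_s|$ and $s|\partial_sp_s|$.

In our space $M$, the complement of a nonempty Zariski open subset of $X^\circ$ has zero
capacity (Lemmas 2.1 and 2.2 of \cite{FS}).

\begin{lem}\label{lSH}
Let $h,f\geq0$ be smooth on such a Zariski open set, with $\triangle h\leq C_0-f$. Then
$\sP_1h\leq h+C_0$, and for each fixed $r\geq1$,
$$\fint_{B(x,r)}(h+f)\,dm\leq C\big(1+\inf_{B(x,r)}h\big),\qquad C=C(n,r,C_0).$$
\end{lem}
\begin{proof}
Since the capacity is zero, $p_s$ is the increasing limit of the Dirichlet heat kernels of
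relatively compact subdomains. The maximum principle gives
$\sP_1h+\int_0^1\sP_sf\,ds\leq h+C_0$. Now use the lower bound in \eqref{eG}.
\end{proof}

\subsection{Strata}
We use the following form of Koll\'ar's linking theorem (Theorems 4.19 and 4.40 of
\cite{Ko}). Let $S$ be a stratum or $Y$ itself, let $S\to\widetilde Z$ be the Stein
factorization of $\pi|_S$, and let $z\in\widetilde Z$ be a scheme point. Consider the strata
in $S$ which are minimal among those whose image contains $z$. They all have the same
dimension and the same image. Any two are joined by a sequence of inclusions, in either
direction, between strata in $S$ with that image. In particular, a stratum which is minimal
among those with image $Z$ has codimension $\nu(Z)$.

The map $\bt$ is nondecreasing on each orthant. Call $\xi\in\Sigma$ \emph{maximal} if
$\sum_a\xi_a=|\gamma|_1$, where $\bt(\xi)=(\alpha,\gamma)$.

\begin{lem}\label{lmove}
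Every $\xi\in\Sigma$ is joined to a maximal point by a finite sequence in which consecutive
points lie in one orthant, are comparable coordinatewise, and have the same value of $\bt$.
\end{lem}
\begin{proof}
Consider weakly decreasing chains of strata. A \emph{move} replaces one member by a
comparable stratum with the same image in $X$, in such a way that we still have a chain.
Keeping the coefficients $s_i$, a move gives a step as in the statement.

We claim the following. Given $S_1\supset\dots\supset S_k$ and $S_1'\subset S_1$ with the
same image, moves inside $S_1$ lead to a chain which begins with $S_1'$. We use induction on
$k$, the case $k=1$ being clear. The stratum $S_1'$ maps onto the Stein factorization
$\widetilde Z$ of $S_1$. Apply the linking theorem at the generic point of the image of $S_2$
in $\widetilde Z$. It joins $S_2$ to a stratum $S_2'\subset S_1'$ by inclusions between
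strata in $S_1$ with the same image. Each upward step is a move. Each downward step is
carried out by the induction hypothesis. Finally we replace $S_1$ by $S_1'$.

Apply the claim to $S_1,S_2,\dots$ in turn. We reach a chain with
${\rm codim}\,S_i=\nu(\pi(S_i))$ for all $i$, and the corresponding point is maximal.
\end{proof}

\subsection{Distances to the centers}
Let $s_a$ define $D_a$, and put $\ell_a=-\log|s_a|^2$. Scale the hermitian metrics so that
the components of the intersections of the sets $\{\ell_a>1\}$ correspond to the strata. Then
$$\pr=(\log^+\ell_a)_a:Y\setminus D\to\Sigma$$
is a continuous map, which we call the \emph{profile}.

Take a higher smooth model $Y'\to Y$ with a reduced simple normal crossing divisor $D'+E'$.
We require that it contain the exceptional locus and the total transform of $D+E$, and that
$D'$ consist exactly of its lc places. Put $\fe=\log(2+|\log|s_{E'}|^2|)$. We will enlarge
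$Y'$ and $E'$ finitely many times, which can only increase $\fe$, up to a constant. The
measure $\mu$ has logarithmic poles along $D'$ and milder poles along $E'$. Hence
\begin{equation}\label{etail}
\mu\big(\{t_n\leq u,\ e^{\fe}>N\}\big)\leq Ce^{Cu-cN}.
\end{equation}
The same bound holds for the logarithmic volume form of $(Y,D)$, with $|\pr|\leq u$ in place
of $t_n\leq u$. We also have
\begin{equation}\label{etrop}
\bt_j(\pr(y))-C\leq t_j(y)\leq\max\big(\bt_j(\pr(y)),\fe(y)\big)+C .
\end{equation}
Indeed, if $\bt_j(\pr(y))=\lambda>0$, then $y$ is within $C\exp(-e^\lambda/2)$ of a stratum
mapping into $V_j$. For the upper bound let $Y'$ principalize the ideal of $V_j$. Then
$e^{t_j}$ is bounded by $C(1+\max\ell_F)$, over the components $F$ of $D'+E'$ which map into
$V_j$. If $F\subset D'$, its center on $Y$ is a stratum $S$ mapping into $V_j$, and
$\ell_a\geq c\,\ell_F-C$ for $a\in J(S)$.

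We start from the known estimate
\begin{equation}\label{ecrude}
-Ct_n\leq\varphi\leq C,
\end{equation}
see \cite{DGG,Ta}. To recall the reason, let the sections $\mathbf s$ generate the ideal of
$V_n$, scaled so that $\phi=-N\log(-\log|\mathbf s|^2)$ is $\theta/2$-psh. For $N>2n+1$ the
measure $e^\phi\mu$ has density in $L(\log L)^{n+1}$. By Ko\l odziej's estimate,
$(\theta/2+dd^cu)^n=e^{u+\phi}\mu$ has a bounded solution, and $u+\phi$ is a subsolution of
\eqref{eKE}.

\subsection{Affine charts}
General linear projections give finitely many affine open sets $U$, with compact subsets
$K\subset U$ whose interiors cover $X$, and finite maps $(z_1,\dots,z_n):U\to\C^n$. We may
assume that $(z_1,\dots,z_{\dim Z})$ is finite on $Z\cap U$ for each lc center $Z$. Choose
$P_b\in\C[z_1,\dots,z_b]$ vanishing on $V_b\cap U$, of positive degree in $z_b$ and with
constant leading coefficient. Scale it so that $|P_b|\leq e^{-1}$ on $K$. Then
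$P=(P_1,\dots,P_n)$ is finite, and $-\log|P_b|\geq ce^{t_b}$ on $K$. For
$1\leq T_1\leq\dots\leq T_n$ put
$$u_T=\max_b\ T_b^{-1}\log|P_b| .$$
The compact set $K_0=\{u_T\leq0\}$ does not depend on $T$. Fix a smooth function $\rho_U$
with $dd^c\rho_U\geq\theta$ near $K_0$.

\begin{lem}\label{larea}
Let $\phi$ be psh near $K_0$, with $|\phi|\leq1$.
\begin{enumerate}
\item $\int_{\{u_T\leq-1/2\}}(dd^c\phi)^n\leq C/(T_1\cdots T_n)$.
\item If $\Gamma\subset U$ is an algebraic curve on which $z_1,\dots,z_{b-1}$ are constant,
then $\int_{\Gamma\cap\{u_T\leq-1/2\}}dd^c\phi\leq C\deg\Gamma/T_b$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Summing $\phi$ over the fibres of $P$ gives a bounded psh function on the unit polydisc.
Its Monge-Amp\`ere measure dominates $P_*(dd^c\phi)^n$. The polydisc with radii $e^{-T_b/2}$
has Bedford-Taylor capacity $C/(T_1\cdots T_n)$.

(2) On $\Gamma$, the function $\max(u_T,0)$ is subharmonic and grows at most like
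$CT_b^{-1}\log|z|$. So its Riesz mass is at most $C\deg\Gamma/T_b$. Let
$w=\max(u_T,-1)$. Integration by parts gives
$\int\max(-w,0)\,dd^c(1+\phi)\leq2\int dd^c\max(w,0)$, and the claim follows.
\end{proof}

\section{Estimates of the potential}

In this section we show that the leading term of $\varphi$ is $-|t|_1$.

\subsection{Monomial coordinates}
The following lemma replaces a toroidal structure. Its proof uses logarithmic differentials
of valued fields, as in \cite{Te}.

\begin{lem}\label{lco}
Each $K$ is covered by a proper subvariety and finitely many Borel sets $A$ with the
following property. There are algebraically independent functions $g_b=G_b/G_b'$, with
$G_b,G_b'\in\C[z_1,\dots,z_b]$, such that on $A$
\begin{enumerate}
\item $\mu\leq C|d\log g_1\wedge\dots\wedge d\log g_n|^2$;
\item the $l$-th largest of the functions $\beta_b=\log(2+|\log|g_b||)$ is at most
$\max(t_{n+l},\fe)+C$;
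\item $|\log|G_b||+|\log|G_b'||\leq C\exp\max(t_b,\fe)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (3) holds on $K$ for every nonzero $G\in\C[z_1,\dots,z_b]$. Indeed, enlarge $Y'$ so that
$G$ is locally a monomial times a unit. If $G$ vanishes on a component of $D'$ with center
$Z$ meeting $U$, then $\dim Z<b$ by the choice of the $z_i$. So $Z\subset V_b$.

Suppose that no finite covering exists. Then some ultrafilter on $K$ contains no proper
subvariety and no set $A$ as above. We will construct such an $A$ in it. The rational
functions which are bounded on some member form a valuation ring of $\C(X)$. Extend it to a
valuation ring $\cO$ of the algebraic closure. Put $L_b=\C(z_1,\dots,z_b)$, and let
$\Lambda_b$ be the $\cO$-module of differentials generated by $d\log f$, $f\in L_b^*$.

First, $d\log f\in\Lambda_b$ for every $f\neq0$ algebraic over $L_b$. To see this, choose a
smooth projective model of $L_b$ with a simple normal crossing divisor, outside which the
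normalization in $L_b(f)$ is \'etale and $f$ is a unit. By Abhyankar's lemma, $f$ is locally a
monomial times a unit on a Kummer cover. So $d\log f$ is a combination of a basis of
logarithmic forms of the model, with coefficients regular at the center of $\cO$.

Second, an element of $\Lambda_b$ with no $dz_b$ component lies in $\Lambda_{b-1}$. Factor the
finitely many functions involved into terms $z_b-a'$ over $\overline{L_{b-1}}$, and let
$z_b-a$ be the smallest of these terms for the valuation. In
$$d\log(z_b-a')=\frac{z_b-a}{z_b-a'}\,d\log(z_b-a)+\frac{a-a'}{z_b-a'}\,d\log(a-a')$$
both coefficients lie in $\cO$. So our element is in $\cO\,d\log(z_b-a)+\Lambda_{b-1}$, and
its first term must vanish.

Near the limit point of the ultrafilter on $Y$ we have
$\mu\leq C|\bigwedge d\log f_i|^2$ for rational functions $f_1,\dots,f_n$. The $d\log f_i$ lie
in the span of finitely many $d\log f$, $f\in L_n^*$. Among these $f$ and $z_n$, choose $g_n$
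for which $\partial_{z_n}\log f$ is largest. By the second fact, all the $d\log f_i$ lie in
$\cO\,d\log g_n+\Lambda_{n-1}$. Continuing downwards we get
$d\log f_i\in\sum_b\cO\,d\log g_b$. The coefficients are rational functions on $X$, hence
bounded on a member of the ultrafilter. This is (1).

Property (1) is preserved if $g_b$ is replaced by $g_b^{k}\prod_{b'<b}g_{b'}^{k_{b'}}$ with
$k\neq0$. Enlarge $Y'$ so that all $g_b$ are monomial. Near the limit point, each $\log|g_b|$
is a linear combination of the functions $\ell_F$, $F\subset D'+E'$, up to $O(1)$. Only
finitely many orders of growth along the ultrafilter occur among such combinations. So we can
make the order of each $e^{\beta_b}$ minimal under the above replacements.

Let $T$ be the $l$-th largest $e^{\beta_b}$. If $T$ is bounded, (2) is clear. Otherwise at
least $l$ of the $\ell_F$ are at least $cT$. If not, a nontrivial monomial in the $l$ functions
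$g_b$ with largest $\beta_b$ would have smaller order than $T$, which contradicts minimality
for the last index occurring in it. If one of these $F$ lies in $E'$, then
$\fe\geq\log T-C$. If not, we are $e^{-cT}$-close to a stratum of $D'$ of codimension $l$. Its
image in $Y$ is a stratum of codimension at least $l$, so $t_{n+l}\geq\log T-C$.
\end{proof}

\subsection{Lower bound}
Let $\mathbf s$ be a finite system of sections of a fixed ample line bundle, with
$|\mathbf s|\leq1$. For large $C_1$,
$$\triangle\big(-\log|\mathbf s|^2+C_1\varphi\big)\leq C-2\,{\rm tr}_\omega\,\mathbf s^*\omega_{FS}.$$
Apply this first to generators of the ideal of $V_n$. By \eqref{ecrude} we get $h_0\geq2$,
comparable to $e^{t_n}$, with $\triangle h_0\leq C$. Then $\triangle\log h_0\leq C$ as well.
In general, adding $C_2\log h_0+C_3$ gives a function $h_{\mathbf s}\geq2$ with
\begin{equation}\label{eh}
h_{\mathbf s}\asymp-\log|\mathbf s|^2+t_n,\qquad
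\triangle h_{\mathbf s}\leq C-2\,{\rm tr}_\omega\,\mathbf s^*\omega_{FS}.
\end{equation}
The constants depend only on the line bundle. Let $h_j\asymp e^{t_j}+t_n$ correspond to the
ideal of $V_j$, and put
$$\bar t_j(x)=\log\fint_{B(x,1)}h_j\,dm .$$
By Lemma \ref{lSH} and Chebyshev's inequality,
\begin{equation}\label{ebar}
\begin{gathered}
|\bar t(x)-\bar t(x')|\leq C(1+d(x,x')),\qquad \log h_j\geq\bar t_j(x)-C\ \text{ on }B(x,1),\\
m\big(B(x,1)\cap\{\log h_j>\bar t_j(x)+u\}\big)\leq e^{-u}m(B(x,1)).
\end{gathered}
\end{equation}
If $d(o,x)\leq R$, then $\bar t_n(x)\leq CR$ and $m(B(x,1))\geq e^{-CR}$. So \eqref{etail}
with $u=\sqrt N$ gives
\begin{equation}\label{etail2}
m\big(B(x,1)\cap\{e^{\fe}>N\}\big)\leq e^{CR-c\sqrt N}m(B(x,1)).
\end{equation}
Thus $\{\fe>5\log R\}$ is negligible in $B(x,1)$, and the mean of $\fe$ there is $O(\log R)$.

Next regard $G_b,G_b'$ as sections. Apply Lemma \ref{lSH} to $h_{\mathbf s}$ for
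$\mathbf s=(G_b,e^{k}G_b')$, $k\leq0$, and $\mathbf s=(e^{-k}G_b,G'_b)$, $k>0$. This bounds the
mean of $|d\log g_b|^2$ on $\{|\log|g_b|-k|\leq1\}$, uniformly in $k\in\mathbb Z$. Summing over
$k$ gives a form of Nevanlinna's first main theorem: for fixed $r$,
\begin{equation}\label{eNev}
\fint_{B(x,r)}\frac{|d\log g_b|^2}{e^{\beta_b}\beta_b^2}\,dm
\leq C\inf_{B(x,r)}\big(h_{G_b}+h_{G_b'}\big).
\end{equation}

\begin{prop}\label{plow}
For $x\in X^\circ$ we have $\varphi(x)\geq-|\bar t(x)|_1-C\log(2+d(o,x))$.
\end{prop}
\begin{proof}
Let $R=2+d(o,x)$ and $B=B(x,1)$. Write the integrand of \eqref{eNev} as
$\Xi_b\inf_B(h_{G_b}+h_{G'_b})$, so that $\fint_B\Xi_b\leq C$. On $A\cap B$, Lemma \ref{lco}
and Hadamard's inequality give
$$e^{-\varphi}=\frac\mu{\omega^n}\leq C\prod_b|d\log g_b|^2
\leq C\prod_b\Xi_b\,e^{\beta_b}\beta_b^2\,\big(e^{\max(t_b,\fe)}+t_n\big).$$
By Lemma \ref{lco}(2) it follows that
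$$-\varphi\leq|t|_1+\sum_b\log^+\Xi_b+C\fe+C\log(2+t_n).$$
There are finitely many sets $A$. Hence the positive part of $-\varphi-|\bar t(x)|_1$ has mean
$O(\log R)$ on $B$. This holds for all unit balls, so \eqref{eG} and \eqref{ebar} give
$\sP_1\varphi(x)\geq-|\bar t(x)|_1-C\log R$.

Finally $\triangle\varphi\leq2n$, and $\varphi+\epsilon h_0$ is bounded below for
$\epsilon>0$. Apply Lemma \ref{lSH} to it and let $\epsilon\to0$. We get
$\varphi\geq\sP_1\varphi-C$.
\end{proof}

\subsection{Upper bound}
\begin{prop}\label{pup}
For every $N$ we have $\varphi\leq-|\bt(\pr)|_1+o(R)$ uniformly on $\{|\pr|\leq NR\}$.
\end{prop}
\begin{proof}
For $\xi\in\Sigma$ let $\Phi(\xi)$ be the upper limit of $\varphi(y)/R$ as $R\to\infty$ and
$\pr(y)/R\to\xi$. We must show that $\Phi(\xi)\leq-|\bt(\xi)|_1$. The function $\Phi$ is upper
semicontinuous. By the maximum principle on polydiscs it is nonincreasing on each orthant. We
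may assume $\Phi(\xi)>-\infty$ and $\xi\neq0$. We use algebraic local coordinates $w$ on $Y$
with $D_a=\{w_a=0\}$, and we take $\ell_a=-\log|w_a|^2$, which changes it by $O(1)$.

Step 1: Let $\xi$ be interior to the orthant of $S$. Suppose that $y_i\to y_0\in S$ is a
sequence realizing $\Phi(\xi)$. Let $\mathbb B$ be a small ball about $y_0$ in the coordinates
$w_c$, $c\notin J(S)$, and put
$$A_i=\{\ell_a(y_i)/4\leq\ell_a\leq\ell_a(y_i)/2,\ a\in J(S)\}\times\mathbb B .$$
By the maximum principle, $\varphi/R\leq\Phi(\xi)+o(1)$ on a polydisc containing $A_i$. The
submean inequality at $y_i$ then shows that $\varphi/R\to\Phi(\xi)$ in mean on $A_i$. So the
set of such points $y_0$ is open in $S$. It is closed and nonempty, so it is all of $S$.

Step 2: The maximal case. Take $y_0\in S$ general. Then $\mu$ is comparable on $A_i$ to the
uniform measure of mass $e^{R\sum\xi_a+o(R)}$. By \eqref{etrop}, $A_i\subset\{u_T\leq-1\}$ with
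$\log T_b=R\alpha_b+o(R)$, where $\bt(\xi)=(\alpha,\gamma)$. Apply Lemma \ref{larea}(1) to
$\max(\varphi,-NR)+\rho_U$ with $N>-\Phi(\xi)$. We get
$$e^{R\Phi(\xi)+R\sum\xi_a}\preceq\int_{A_i\cap\{\varphi>-NR\}}\omega^n\preceq e^{-R|\alpha|_1}.$$
This proves the proposition for maximal $\xi$.

Step 3: An estimate of Izumi type (compare \cite{BFJ}). Fix an index $a$ of an orthant
containing $\xi$, and let $J=\{b:\xi_b>\xi_a\}$. Let $S'\subset S$ be the strata given by
$J\cup\{a\}$ and $J$. Assume that $\pi(S')=\pi(S)=Z$. Assume also that either $\xi_a=0$, or no
other coordinate equals $\xi_a$. We claim that
\begin{equation}\label{eIz}
\Phi(\xi+\eta e_a)=\Phi(\xi)\quad\text{if}\quad \xi_a<\xi_a+\eta<\min_J\xi_b .
\end{equation}
Let $y_0\in S'$ be a point as in Step 1, with $\pi(y_0)$ interior to some $K$. Let
$q=\dim Z$. Complete $z_1,\dots,z_q$ to a transcendence basis $f$ of $\C(S')$ by functions
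regular at $y_0$. The Jacobian $j$ of $F=((w_b)_{b\in J},w_a,f)$ does not vanish identically on
$S'$. We choose a realizing sequence $y_i$ and a disc through $y_i$, with coordinate $w_a$, on
which the other components of $F$ are constant.

If $\xi_a=0$, take $y_0$ general in $S'$. Then $j(y_0)\neq0$ and there is such a disc of fixed
radius. If $\xi_a>0$, take $H=e^{\lambda R}$, where $\lambda<\xi_a$ is positive and exceeds all
the smaller coordinates of $\xi$. On most of the set $A_i$ we have $|j|\geq e^{-H}$, so we can
choose $y_i$ with this property. By the inverse function theorem, the disc $|w_a|<e^{-3H}$
exists. All coordinates vary on it by $O(e^{-2H})$, so the other entries of the profile do not
change in the limit.

In both cases the disc lies on a curve of bounded degree on which $z_1,\dots,z_q$ are
constant. Its image is within $Ce^{-T/2}$ of $Z$, where $T=\min_J\ell_b(y_i)$. Apply Lemma
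\ref{larea}(2) with $T_b=1$ for $b\leq q$ and $T_b=T/4$ for $b>q$. It shows that
$\phi=\max(\varphi,-NR)+\rho_U$ has Riesz mass $O(R/T)$ on the disc. So the means of $\phi$
over the circles $\{\ell_a=\ell\}$ with $\ell\leq e^{(\xi_a+\eta)R}$ differ by $o(1)$. By the
Poisson formula, $\phi(y_i)$ is at most the mean over a much larger circle, plus $o(R)$. Hence
$\Phi(\xi+\eta e_a)\geq\Phi(\xi)$, which proves \eqref{eIz}.

Step 4: By Lemma \ref{lmove} it remains to show that $\Phi(\xi)=\Phi(\xi')$ when $\xi\leq\xi'$
and $\bt(\xi)=\bt(\xi')$. We raise one coordinate $\xi_a$ at a time. Since $\bt$ stays
constant, the condition $\pi(S')=\pi(S)$ of Step 3 holds along the way. If $\xi_a>0$ equals some
other coordinates, lower these by $\delta$ to get $\xi^\delta$. Then
$$\Phi(\xi)\leq\Phi(\xi^\delta)=\Phi(\xi^\delta+\eta e_a).$$
Letting $\delta\to0$ gives $\Phi(\xi)\leq\Phi(\xi+\eta e_a)$. By semicontinuity this persists
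when $\xi_a+\eta$ reaches the next coordinate. After finitely many steps we get
$\Phi(\xi)\leq\Phi(\xi')$. The reverse inequality is monotonicity.
\end{proof}

\section{Collapsing under a lower Ricci bound}

This section is purely Riemannian, and its notation is independent of the previous one. Let
$(M,d,m)$ be an ${\rm RCD}(-1,N)$ space which is a smooth Riemannian manifold, with its
Riemannian measure, on an open set of full measure. Fix $h\in C_c^\infty((0,\infty))$ with
$|h'|\leq1$. Put $\psi=h^2$, so that $\psi'^2\leq4\psi$, and define
$$\Psi_R(z)=-\frac1R\int_0^\infty\psi''(\lambda)\log m\big(B(z,e^{-\lambda R})\big)\,d\lambda .$$
By Bishop-Gromov, $\Psi_R$ is uniformly bounded. If $m(B(z,r))$ is proportional to
$\prod_k\min(r,e^{-\rho_kR})$ with $\rho_k\geq0$, then $\Psi_R(z)=\sum_k\psi(\rho_k)$. So the
next theorem is an integrated form of the inequality $\sum\dot\rho_k^2\leq1$.

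\begin{thm}\label{tR}
Let $x,y$ depend on $R$, with $L=d(x,y)$ and $L/R\to\delta>0$. Let $\Psi^-,\Psi^+$ and
$\Theta\geq0$ be constants such that
$$\fint_{B(x,1)}(\Psi_R-\Psi^-)_+,\qquad\fint_{B(y,1)}(\Psi^+-\Psi_R)_+,\qquad
\sup_{z\in B(x,4L)}\fint_{B(z,1)}(\Psi_R-\Theta^2)_+$$
all tend to $0$. Then $\Psi^+-\Psi^-\leq2\Theta\delta$.
\end{thm}

Put $\varrho_\tau(z)=p_\tau(z,z)$ and $\tau(\lambda)=e^{-2\lambda R}$. By \eqref{eG}, we change
$\Psi_R$ only by $O(1/R)$ if we redefine it as the Lipschitz function
$$\Psi_R=\frac1R\int\psi''(\lambda)\log\varrho_{\tau(\lambda)}\,d\lambda .$$
We use two symmetric tensors. Gradients are taken at $z$, and $\odot$ is the symmetrized
tensor product:
\begin{align*}
\cI_\tau(z)&=(1-e^{-2\tau})\int\frac{\nabla p_\tau(x,z)\otimes\nabla p_\tau(x,z)}{p_\tau(x,z)}\,dm(x),\\
\cT_\tau(z)&=4\int_0^{\tau/2}\!\!\int\frac{\nabla p_s(x,z)\odot\nabla p_{\tau-s}(x,z)}{\varrho_\tau(x)}\,dm(x)\,ds .
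\end{align*}
Both are bounded for $\tau\leq1$, by \eqref{eG}. The first is the Fisher metric of the heat
kernel. Its monotonicity appears in \cite{CK,Kr}, and we include the short proof.

\begin{lem}\label{lF}
At smooth points, $0\leq\cI_{\tau'}\leq\cI_\tau\leq{\rm Id}$ for $\tau\leq\tau'$.
\end{lem}
\begin{proof}
Let ${\rm Var}_\tau f=\sP_\tau f^2-(\sP_\tau f)^2$, evaluated at $z$. By Cauchy-Schwarz,
$$\cI_\tau(e,e)=(1-e^{-2\tau})\sup_f\frac{(\partial_e\sP_\tau f)^2}{{\rm Var}_\tau f}.$$
Put $k(s)=\sP_s|\nabla\sP_{\tau'-s}f|^2(z)$. By the Bakry-\'Emery inequality, $e^{2s}k(s)$ is
nondecreasing. Since ${\rm Var}_\tau(\sP_{\tau'-\tau}f)=2\int_0^\tau k$, the quotient
${\rm Var}_\tau(\sP_{\tau'-\tau}f)/(1-e^{-2\tau})$ is nondecreasing in $\tau$ and at least
$k(0)$. Both inequalities follow.
\end{proof}

The next lemma rests on the fact that most scales at most points are Euclidean, as in
\cite{KW}. We use a scale invariance argument in the spirit of Preiss \cite{Pr}.

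\begin{lem}\label{lE}
Let $0<\lambda_0<\lambda_1$. Uniformly in $x$, as $R\to\infty$,
$$\int_{\lambda_0}^{\lambda_1}\fint_{B(x,1)}\Big(|\cT_\tau-\cI_\tau|
+|\tr\cI_\tau+2\tau\partial_\tau\log\varrho_\tau|\Big)\Big|_{\tau=\tau(\lambda)}dm\,d\lambda\to0 .$$
\end{lem}
\begin{proof}
The pointed ${\rm RCD}(-1,N)$ spaces with unit ball of measure one form a compact metrizable
space for measured Gromov-Hausdorff convergence. Let $b$ be the distance to the set of
Euclidean spaces. For $r\leq1$, let $b_r$ be $b$ evaluated after blowing up by $r^{-1}$. Let
$\bar b_r$ be the mean of $b_r$ over all base points in the unit ball. These functions are
continuous.

Choose $z\in B(x,1)$ and $\lambda\in[\lambda_0,\lambda_1]$ uniformly at random, and blow up $M$
at $z$ by $e^{\lambda R}$. Any limit of the laws of these random spaces is invariant under
blow-ups. By Fubini's theorem and Bishop-Gromov, it satisfies
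$\mathbb Eb_r\leq C\,\mathbb E\bar b_r$. Almost every point of an RCD space has Euclidean
tangent cones \cite{MN}, so $\bar b_r\to0$ as $r\to0$. Hence $\mathbb Eb=\mathbb Eb_r\to0$. So
our random space is close to a Euclidean space with probability tending to one.

On $\R^k$ we have $\cT_\tau={\rm Id}$ and $-2\tau\partial_\tau\log\varrho_\tau=k$, and
$\cI_\tau={\rm Id}$ when the factor $1-e^{-2\tau}$ is replaced by $2\tau$. Under measured
Gromov-Hausdorff convergence, heat kernels converge locally uniformly and strongly in
$W^{1,2}_{\rm loc}$ \cite{AHT}. The squared norm of $\cT_\tau-\cI_\tau$ is an integral of
products of inner products of their gradients. By \eqref{eG} we may pass to the limit in it,
and likewise in the second term. So the mean of the integrand over $B(z,\sqrt\tau)$ is small
whenever the blow-up at $z$ is close to Euclidean. Another use of Fubini's theorem completes the
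proof.
\end{proof}

\begin{lem}\label{lW}
Let $\hm=e^wm$ be a finite measure with $|\nabla w|\leq C_0$. Let $v$ be $C^2$ on the smooth
part, with $|\nabla v|+|\triangle v|\leq C_0$ and
$\fint_{B(z,1)}(|\Hess v|^2+|\nabla\triangle v|^2)\leq C_0$ for all $z$. Then
$$R\int\langle\nabla v,\nabla\Psi_R\rangle\,d\hm\leq
2\Big(\int\Psi_R\,d\hm+o(1)\hm(M)\Big)^{1/2}\|\Hess v\|_{L^2(\hm)}+o(1)\hm(M),$$
where $o(1)$ depends only on $N$, $C_0$ and $h$.
\end{lem}
\begin{proof}
We use a commutator identity of the type found in \cite{AT,BS}. Fix a smooth point $x$ and put
$a=p_s(x,\cdot)$, $b=p_{\tau-s}(x,\cdot)$, $H=\Hess v$. Let
$G(s)=\int\langle\nabla v,a\nabla b-b\nabla a\rangle\,dm$. Then $G(\tau/2)=0$, and
$G(0^+)=\langle\nabla v,\nabla\varrho_\tau\rangle+\varrho_\tau\triangle v$ at $x$. We have
$$\int\langle\nabla v,\triangle a\nabla b+\triangle b\nabla a\rangle
=\int\big(-2H(\nabla a,\nabla b)+\triangle v\langle\nabla a,\nabla b\rangle\big),$$
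and this gives $G'=\int(-4H(\nabla a,\nabla b)+\triangle v\,\triangle(ab))$. Therefore
$$\langle\nabla v,\nabla\log\varrho_\tau\rangle(x)=-\triangle v(x)+\frac1{\varrho_\tau(x)}
\int_0^{\tau/2}\!\!\int\big(4H(\nabla a,\nabla b)+\langle\nabla\triangle v,\nabla(ab)\rangle\big)\,dm\,ds .$$
Integrate in $x$ against $\hm$. By \eqref{eG}, the last term contributes
$O(\sqrt\tau)\hm(M)$. Moving the weight $e^w$ from $x$ to the inner variable causes an error of
the same size. Now multiply by $\psi''$ and integrate in $\lambda$. The term $\triangle v$ drops
out, since $\int\psi''=0$. By Lemma \ref{lE} we may replace $\cT$ by $\cI$, and we get
$$R\int\langle\nabla v,\nabla\Psi_R\rangle\,d\hm
=\int\!\!\int\psi''(\lambda)\langle H,\cI_{\tau(\lambda)}\rangle\,d\lambda\,d\hm+o(1)\hm(M).$$
By Lemma \ref{lF}, $d\cI=d_\lambda\cI_{\tau(\lambda)}$ is a measure with values in nonnegative
tensors, of total mass at most ${\rm Id}$. So at almost every point
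$$\Big|\int\psi'\langle H,d\cI\rangle\Big|^2\leq\int\psi'^2\,\tr d\cI\cdot\int\tr(H^2d\cI)
\leq4|H|^2\int\psi\,\tr d\cI .$$
Finally $\int\psi\,\tr d\cI=-\int\psi'\,\tr\cI\,d\lambda$. By Lemma \ref{lE} we may replace
$\tr\cI$ here by $-2\tau\partial_\tau\log\varrho_\tau=R^{-1}\partial_\lambda\log\varrho_{\tau(\lambda)}$,
with an error $o(1)\hm(M)$ in $L^1(\hm)$. This turns the integral into $\Psi_R$. The lemma
follows by Cauchy-Schwarz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tR}]
Fix a small $\epsilon>0$, and take $k$ large in terms of $\epsilon$. Put
$\chi_1=(1-d(x,\cdot))_+$, $\chi_2=(1-d(y,\cdot))_+$, and
$$f_i=\int_0^\infty e^{-k^2s}\sP_s\chi_i\,ds,\qquad a_i=\log f_i,\qquad\hm=f_1f_2\,m,\qquad
G=\int\chi_1f_2=\int\chi_2f_1 .$$
Then $\triangle f_i=k^2f_i-\chi_i$. By \eqref{eG},
$$C^{-1}e^{-(1+\epsilon)kd(x,\cdot)}\leq f_1\leq Ce^{-(1-\epsilon)kd(x,\cdot)},$$
and similarly for $f_2$. Hence $\hm$ is finite and $\hm(M\setminus B(x,3L))\leq e^{-cL}G$. The
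Harnack inequality and the gradient estimate for the Poisson equation \cite{Ji} give
$|\nabla a_i|\leq C$. We have
$$\triangle a_i=k^2-|\nabla a_i|^2-\chi_i/f_i .$$
So the local Bochner inequality shows that $v=a_2-a_1$ and $\hm$ satisfy the hypotheses of Lemma
\ref{lW}. Integration by parts gives
\begin{equation}\label{eflux}
\int\langle\nabla v,\nabla u\rangle\,d\hm=\int u\,(\chi_2f_1-\chi_1f_2)\,dm
\end{equation}
for the functions $u$ used below. The two measures on the right have mass $G$. They are
supported in the unit balls about $y$ and $x$, with density at most $CG/m(B)$ on these balls $B$.

Take $u=a_1$ in \eqref{eflux}, and use
$\int\langle\nabla a_1,\nabla a_2\rangle\,d\hm=G-k^2\hm(M)$. We get
$$\int|\nabla a_1|^2d\hm+k^2\hm(M)\leq G\big((1+\epsilon)kL+C\big).$$
With $q=|\nabla a_1|^2$, the Bochner inequality reads
$$\tfrac12\triangle q+\langle\nabla a_1,\nabla q\rangle
\geq|\Hess a_1|^2-q-\langle\nabla a_1,\nabla(\chi_1/f_1)\rangle .$$
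The integral of the left side against $\hm$ is $-\frac12\int\langle\nabla v,\nabla q\rangle\,d\hm$,
which is $O(G)$ by \eqref{eflux}. The last term also contributes $O(G)$. Therefore
$$2k\,\hm(M)^{1/2}\|\Hess a_1\|_{L^2(\hm)}\leq\int|\Hess a_1|^2d\hm+k^2\hm(M)
\leq G\big((1+\epsilon)kL+C\big).$$
The same holds for $a_2$. So $\hm(M)\leq CGL$ and
$$\hm(M)^{1/2}\|\Hess v\|_{L^2(\hm)}\leq G\big((1+\epsilon)L+C\big).$$

Now take $u=\Psi_R$ in \eqref{eflux}. The right side is at least $G(\Psi^+-\Psi^--o(1))$. The
third hypothesis gives $\int\Psi_R\,d\hm\leq(\Theta^2+o(1))\hm(M)$. By Lemma \ref{lW}, the left
side is at most $G(2\Theta(1+\epsilon)\delta+o(1))$. Let $R\to\infty$ and then $\epsilon\to0$.
\end{proof}

\section{Metric structure of the limit space}

We return to the completion $M$ of Theorem \ref{tFS}. Fix a sequence $R\to\infty$ and a
nonprincipal ultrafilter, and take all limits along it. Let $(M_\infty,d_\infty)$ be the
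ultralimit of $(M,R^{-1}d,o)$. It is a geodesic space, and we write its points as $[x_R]$. We
will show that it is isometric to $\cC$.

\subsection{Upper bound for the distance}
Take finitely many coordinate polydiscs on $Y$ adapted to $D+E$, with
$D=\{w_1\cdots w_p=0\}$, and again put $\ell_a=-\log|w_a|^2$. A \emph{box} is a set
$$Q_\tau=\{\tau_a\leq\log\ell_a\leq\tau_a+1\ (a\leq p),\quad|w_c|\leq1/4\ (c>p)\},\qquad\tau_a\geq2 .$$
We choose the polydiscs so that the boxes cover $Y\setminus D$. Let $\lambda_Q$ be the
probability measure on $Q$ which is uniform in $\log\ell_a$, $\arg w_a$ and $w_c$. We only
consider boxes with $|\tau|=O(R)$.

Let $F$ be a $1$-Lipschitz function on $M$. Write $F_Q=F(\tau)$ for its mean on $Q=Q_\tau$, and
let $f(\tau)$ be the mean of a local potential $\varphi+O(1)$ of $\omega$. By
\eqref{etail}--\eqref{ecrude}, $f=O(R)$. For $v\in\R^p$ consider the vector field
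$W=\sum v_a\ell_a\partial_{\ell_a}$. In the coordinates $\log w_a$, $|W|^2$ is half the sum of
the second derivatives of the potential in the directions $W$ and $JW$. The latter has mean zero
on each torus. Hence, in the sense of distributions,
\begin{equation}\label{eEu}
(\partial_vF)^2\leq\int|W|^2d\lambda_Q\leq\frac12\Big(\partial_v^2f-\sum_av_a^2\,\partial_af\Big).
\end{equation}
Integrating along a coordinate direction gives
\begin{equation}\label{eHo}
|F(\tau+se_a)-F(\tau)|\leq C\sqrt{sR}.
\end{equation}
Rescale each $\log w_a$ by $e^{-\tau_a}$. Then a box lifts to a product of plane domains of unit
size, on which $F$ has Dirichlet energy $O(R)$. By the Poincar\'e inequality, the means of $F$ on
two boxes with a definite overlap differ by $O(\sqrt R)$.

\begin{lem}\label{lbox}
Outside a negligible subset of $Q=Q_\tau$ we have
$$t=\bt(\tau)+o(R),\qquad\varphi=-|\bt(\tau)|_1+o(R),\qquad F=F_Q+o(R).$$
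Moreover $f(\tau)=-|\bt(\tau)|_1+o(R)$. The estimates are uniform in $F$.
\end{lem}
\begin{proof}
The estimate of $t$ follows from \eqref{etail} and \eqref{etrop}. For $F$ we apply Trudinger's
inequality on slices, as in \cite{DMV}. Suppose that on a slightly larger box
$\varphi\leq a+\varpi$, and $\varphi\geq a-\varpi$ outside a negligible set, where $\varpi\geq1$.
On all coordinate slices of the lifted box, except a negligible family, the potential then has
Riesz mass $O(\varpi)$. So $F$ has energy $O(\varpi)$ on these slices. Join two points by
changing one coordinate at a time, and use Trudinger's inequality on each slice. We obtain
\begin{equation}\label{eTr}
\lambda_Q\big(|F-F_Q|>s\big)\leq Ce^{-cs^2/\varpi}+\text{negligible}.
\end{equation}

By \eqref{ecrude} we can take $\varpi=CR$. For $F=d(o,\cdot)$ we have $F_Q=O(R)$ by \eqref{eHo}.
So $d(o,\cdot)\leq R^2$ outside a negligible set. There Proposition \ref{plow} and \eqref{ebar}
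give $\varphi\geq-|t|_1-C\log R$. With Proposition \ref{pup} this proves the estimates of
$\varphi$ and $f$, also on larger boxes. Now we can take $\varpi=o(R)$ in \eqref{eTr}, and the
estimate of $F$ follows.
\end{proof}

\begin{prop}\label{pPi}
There is a surjective $1$-Lipschitz map $\Pi:\cC\to M_\infty$ with $\Pi(0)=[o]$. If
$[x_R]=\Pi(\xi)$ and $\bt(\xi)=(\alpha,\gamma)$, then
$$\bar t(x_R)/R\to(\alpha,\gamma),\qquad m(B(x_R,1))=e^{-R|\alpha|_1+o(R)}.$$
\end{prop}
\begin{proof}
Step 1: Let $F=d(y_R,\cdot)$ with $[y_R]\in M_\infty$. For $\xi\in\Sigma$ choose boxes $Q$ with
$\tau/R\to\xi$, and put $u(\xi)=\lim F_Q/R$. Each stratum is connected and covered by finitely
many charts. So \eqref{eHo} and the remark after it show that $u$ is well defined and
continuous, and that the convergence is locally uniform.

On an open chamber of an orthant, where the $\xi_a$ are distinct, each $\bt_j$ is zero or equal
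to one of the $\xi_a$. Let $k_a$ be the number of $j$ with $\bt_j=\xi_a$. Test \eqref{eEu} against
a smooth function of $\tau/R$. By Lemma \ref{lbox}, the term $\partial_v^2f$ tends weakly to zero
and $-\partial_af$ tends weakly to $k_a$. Hence
$$(\partial_vu)^2\leq\frac12\sum_ak_av_a^2=\|d\bt(v)\|^2 .$$
So $u$ descends to a $1$-Lipschitz function on $\cC$.

Step 2: Half of the box $Q$ lies in $B(o,CR)$, which is covered by $e^{CR}$ unit balls. One of
these, say $B(x_R,1)$, is not negligible in $Q$. By Lemma \ref{lbox}, $d(x_R,\cdot)=o(R)$ outside a
negligible subset of $Q$. Put $\Pi(\xi)=[x_R]$. Then $u(\xi)=d_\infty([y_R],\Pi(\xi))$ for every
$[y_R]$. So $\Pi$ is well defined and $1$-Lipschitz on $\cC$.

Conversely, let $[x_R]\in M_\infty$. By \eqref{ebar}, half of $B(x_R,1)$ has $t_n\leq CR$, and so
is covered by $O(R^n)$ boxes. For one of them $m(Q\cap B(x_R,1))\geq e^{-CR}$. The density of $m$
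has norm at most $e^{CR}$ in $L^r(\lambda_Q)$ for some $r>1$. So $B(x_R,1)$ is not negligible in
$Q$, and $[x_R]$ is in the image of $\Pi$.

Step 3: Take a point $y\in Q$ outside the negligible sets. Since $d(x_R,y)=o(R)$, \eqref{ebar}
gives $\bar t_j(x_R)\leq R\,\bt_j(\xi)+o(R)$. By Proposition \ref{plow},
$$-|\bar t(x_R)|_1-o(R)\leq\varphi(y)=-R|\bt(\xi)|_1+o(R).$$
Hence $\bar t(x_R)/R\to\bt(\xi)$. By \eqref{ebar}, we have $t=R\,\bt(\xi)+o(R)$ and
$\varphi\geq-CR$ on most of $B(x_R,1)$. So Lemma \ref{larea}(1) gives
$m(B(x_R,1))\preceq e^{-R|\alpha|_1}$.

For the lower bound we may assume that $\xi$ is maximal, by Lemma \ref{lmove}. On a definite part
of $Q$ the density of $\mu$ with respect to $\lambda_Q$ is at least
$ce^{\sum\tau_a}=e^{R|\gamma|_1+o(R)}$. So there is a subset $Q'\subset Q$, outside all the
negligible sets above, with
\begin{equation}\label{eQ}
m(Q')\succeq e^{-R|\alpha|_1},\qquad Q'\subset B(x_R,o(R)).
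\end{equation}
Bishop-Gromov completes the proof.
\end{proof}

\subsection{Volume of small balls}
\begin{prop}\label{psmall}
Let $[x_R]=\Pi(\xi)$ and $\bt(\xi)=(\alpha,\gamma)$. Then assertions (2) and (3) of Theorem
\ref{t2} hold on $B=B(x_R,1)$. Moreover $\gamma_{\sigma(b)}\leq\alpha_b$ for all $b$.
\end{prop}
\begin{proof}
Step 1: Outside a subset of $B$ of relative measure $o(1)$ we have $t=R\,\bt(\xi)+o(R)$ and
$\fe\leq5\log R$. There $\varphi=-R|\bt(\xi)|_1+o(R)$, by \eqref{etrop} and Propositions
\ref{plow} and \ref{pup}. This proves (2).

Cut this part of $B$ according to the sets of Lemma \ref{lco} and the integers
$\lceil\beta_b\rceil$. There are $O(R^n)$ pieces. We discard those of measure less than
$R^{-n-1}m(B)$. Fix one of the others, call it $A$, and let $\beta_b$ now denote these integers.
The map $g=(g_1,\dots,g_n)$ has a fixed finite degree. It sends $A$ into the flat manifold
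$$\mathbb F=\prod_b\{|\log|\zeta_b||\leq e^{\beta_b}\}\subset(\C^*)^n,\qquad
ds^2=\sum_be^{-R\alpha_b-\beta_b}|d\log\zeta_b|^2 .$$
This is a product of intervals and circles with lengths comparable to
$e^{-(R\alpha_b\pm\beta_b)/2}$. Its volume is comparable to $e^{-R|\alpha|_1}$. By Lemma
\ref{lco}(1),
$$m|_A\preceq e^{\sum\beta_b-R|\gamma|_1}\,g^*\vol_{\mathbb F}.$$
Since $m(A)\succeq e^{-R|\alpha|_1}$, we get $\sum\beta_b\geq R|\gamma|_1-o(R)$. By Lemma
\ref{lco}(2), it follows that $\beta_b=R\gamma_{\sigma(b)}+o(R)$ for a permutation $\sigma$. By
Lemma \ref{lco}(3), $\gamma_{\sigma(b)}\leq\alpha_b$. Thus
\begin{equation}\label{eA}
m|_A\preceq g^*\vol_{\mathbb F},\qquad\vol(\mathbb F)\preceq m(A).
\end{equation}
Let $r=e^{-\lambda R}$, and let $V(r)$ be the volume of an $r$-ball in $\mathbb F$. It remains to
show that $m(B(y,r))=e^{o(R)}V(r)$ for all $y\in A$ outside a set of relative measure $o(1)$. We
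will discard several such sets. Each time we use Chebyshev's inequality with a factor $e^{o(R)}$
which grows fast enough.

Step 2: The upper bound. Cut off the functions $\log|g_b|$ and $g_b/|g_b|$ where $|\log|g_b||$ is
between $e^{\beta_b}$ and $2e^{\beta_b}$. By \eqref{eNev} and Lemma \ref{lco}(3), we get Sobolev
functions whose squared gradients have mean $\preceq e^{R\alpha_b+\beta_b}$ on any fixed multiple
of $B$. The Poincar\'e inequality bounds difference quotients by the maximal function of the
gradient. So $g:A\to\mathbb F$ is $e^{o(R)}$-Lipschitz after we discard a small set. By
\eqref{eA}, $m(A\cap B(y,r))\preceq V(r)$ for $y\in A$. By the Vitali covering lemma,
$m(B(y,r))\preceq m(A\cap B(y,r))$ for most $y\in A$.

Step 3: The lower bound. Choose $T_b$ with $\log T_b=R\alpha_b+o(R)$ and $A\subset\{u_T\leq-1\}$.
Put $\eta=\chi(u_T)e^{\varphi/2R}$, where the cut-off $\chi$ is $1$ on $(-\infty,-1]$ and $0$ on
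$[-1/2,\infty)$. Then $\eta\geq c_0>0$ on $A$.

Let $\Gamma$ be the inverse image under $g$ of a general line in the direction $\zeta_b$. It has
bounded degree, and $z_1,\dots,z_{b-1}$ are constant on its components. Apply Lemma
\ref{larea}(2) to the bounded psh functions $e^{u_T}$ and $e^{\varphi/R}+C\rho_U$. This gives
$$\int_\Gamma\big(\eta^2\omega+d\eta\wedge d^c\eta\big)\leq CR/T_b .$$
Over a Zariski open set, $g$ is a finite covering by a subset of $X^\circ\cap U$. Define
$$H=\sum\big(\eta\,\|dg^{-1}\|+|d(\eta\circ g^{-1})|\big),$$
where the sum is over the local inverses and the norms refer to $\mathbb F$ and $\omega$. The
$b$-th factor of $\mathbb F$ has area comparable to $e^{-R\alpha_b}$. So the last estimate and
Fubini's theorem give $\fint_{\mathbb F}H^2\preceq1$.

Divide $\mathbb F$ into $O(\vol(\mathbb F)/V(r))$ convex cells of diameter $O(r)$. By the segment
inequality, each cell $\Omega$ contains a point $\zeta_0$ such that
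$$\int_\Omega\Big(\int_{[\zeta,\zeta_0]}H\Big)d\vol(\zeta)\leq Cr\int_\Omega H .$$
By \eqref{eA}, for most $y\in A$ the segment from $g(y)$ to the point $\zeta_0$ of its cell has
$\int H\preceq r$ and avoids the branch locus. Lift this segment starting at $y$. Along the lift
$\eta\geq c_0/2$, because $\int H\to0$. So the lift has length $\preceq r$, and it ends in
$g^{-1}(\zeta_0)$.

Thus most of $A$ is covered by $O(\vol(\mathbb F)/V(r))$ balls of radius $e^{o(R)}r$. By
\eqref{eA}, most points of $A$ lie in one of these balls of measure $\succeq V(r)$. Bishop-Gromov
then gives $m(B(y,r))\succeq V(r)$.
\end{proof}

\subsection{Separation of points}
\begin{prop}\label{pinj}
The map $\Pi:\cC\to M_\infty$ is a homeomorphism.
\end{prop}
\begin{proof}
By Proposition \ref{pPi} and \eqref{ebar}, $\|\bt(\xi)\|\leq Cd_\infty([o],\Pi(\xi))$. So $\Pi$
is proper, and it suffices to prove that it is injective. Suppose that
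$\Pi(\xi)=\Pi(\xi')=[x_R]$ for maximal points $\xi,\xi'\in\Sigma$ with different images in $\cC$.
Then $\bt(\xi)=\bt(\xi')=\bt^0$. For small $\delta$, the component $\Omega$ of
$\{\max_j|\bt_j-\bt^0_j|<3\delta\}$ which contains $\xi$ does not contain $\xi'$.

Choose $r=o(R)$, $r\geq1$, such that $B(x_R,r)$ contains the sets $Q'$ of \eqref{eQ} for both
points. Each of them has relative measure $\succeq1$ in this ball. Let $\chi$ be a cut-off which is
$1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. On $B(x_R,2r)$ define
$$F=\mathbf 1_{\{\pr/R\in\Omega\}}\cdot\chi\big(-\log|s_{E'}|^2-R^6\big)\cdot
\prod_j\chi\big(\log h_j-R\,\bt^0_j-\delta R\big).$$
By \eqref{ebar} and \eqref{etrop}, each coordinate of $\bt(\pr)/R$ is within $2\delta$ of that of
$\bt^0$ on the support of the cut-offs. So the indicator function is locally constant there, and
$F$ is locally Lipschitz on a Zariski open set.

By Lemma \ref{lSH} applied to $\log h_j$, the mean of $|\nabla\log h_j|^2$ on each unit ball is
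$O(R)$. The gradient of the $j$-th cut-off is supported in a set of relative measure
$\preceq e^{-\delta R}$. For the first cut-off $\chi_0$ we have
$$d\chi_0\wedge d^c\chi_0\leq C\big(C\omega_{Y'}+dd^c\log(|s_{E'}|^2+e^{-R^6})\big),$$
where $\omega_{Y'}$ is a K\"ahler form. The right side is a closed semipositive form in a fixed
class, so its integral against $\omega^{n-1}$ on $X^\circ$ is bounded. The gradient of $\chi_0$ is
supported in a negligible set, by \eqref{etail2}. Therefore $F$ is a Sobolev function and
$$\fint_{B(x_R,2r)}|\nabla F|\preceq e^{-\delta R/2}.$$
By the Poincar\'e inequality, $F$ is within $e^{-\delta R/2+o(R)}$ of a constant in mean on
$B(x_R,r)$. But $F=1$ on one of the two sets $Q'$ and $F=0$ on the other. This is a contradiction.
\end{proof}

\subsection{Isometry of $\Pi$}
We now complete the proofs of the results in the introduction.

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
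Identify $M_\infty$ with $\cC$ as a topological space. Fix a point $p$, write
$\bt(p)=(\alpha^0,\gamma^0)$, and put $F(q)=\|\bt(q)-\bt(p)\|$. Near $p$, every point $q$ lies in a
common closed cone with $p$. So $F(q)=d_\cC(p,q)$ there. Consider the finite set
$$\mathcal A=\{0\}\cup\big\{\tfrac12(\alpha^0_b\pm\gamma^0_l):1\leq b,l\leq n\big\}.$$
If $q$ is near $p$ and $\bt(q)=(\alpha,\gamma)$, then for every permutation $\sigma$,
$$\sum_{b,\pm}\dist\Big(\frac{\alpha_b\pm\gamma_{\sigma(b)}}2,\mathcal A\Big)^2
=\frac12\big(|\alpha-\alpha^0|^2+|\gamma-\gamma^0|^2\big)=F(q)^2 .$$
On a large bounded interval of $[0,\infty)$, approximate $\dist(\cdot,\mathcal A)$ uniformly by
functions $h\in C_c^\infty((0,\infty))$ with $|h'|\leq1$. For $\psi=h^2$ and $\rho\geq0$ we have
$\int\psi''(\lambda)\max(\lambda,\rho)\,d\lambda=\psi(\rho)$. So Proposition \ref{psmall} shows
that on unit balls about $x_R$, where $[x_R]=q$, the function $\Psi_R$ is asymptotically as close to
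$F(q)^2$ as we wish, in mean. This holds for every sequence of centers, so it holds uniformly.
Theorem \ref{tR} now gives, for $q,q'$ near $p$,
$$F(q')^2-F(q)^2\leq2\,d_\infty(q,q')\sup_{B(q,5d_\infty(q,q'))}F .$$
Along a unit speed geodesic starting at $p$, the upper derivative of $F^2$ is therefore at most
$2F$. Hence
$$d_\cC(p,q)=F(q)\leq d_\infty(p,q)\quad\text{for $q$ near $p$}.$$
This holds at every $p$, and $M_\infty$ is geodesic. So $\Pi^{-1}$ is $1$-Lipschitz, and $\Pi$ is
an isometry.

Every ultralimit of $(M,R^{-1}d,o)$ is thus isometric to the proper space $(\cC,0)$. This implies
pointed Gromov-Hausdorff convergence and proves Theorem \ref{t1}. Since
$d_\cC(0,\xi)=\|\bt(\xi)\|$, Theorem \ref{t2} follows from Propositions \ref{pPi} and
\ref{psmall}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
We have $\|v_Z\|^2=\frac12(c(Z)+\nu(Z))$. If $(\alpha,\gamma)=\sum s_iv_{Z_i}$ with $s_i\geq0$,
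then
$$|\alpha|_1=\sum s_ic(Z_i)\geq\kappa\sum s_i\|v_{Z_i}\|\geq\kappa\|(\alpha,\gamma)\| ,$$
with equality along a suitable ray. By Proposition \ref{pPi}, every unit ball at distance $R$ from
$o$ has measure $\preceq e^{-\kappa R}$, and some have measure $\succeq e^{-\kappa R}$. By Theorem
\ref{t1} and Bishop-Gromov, $B(o,R)$ is covered by $e^{o(R)}$ unit balls. Summing over annuli of
width one gives the result. The bounds on $\kappa$ follow from $1\leq\nu(Z)\leq c(Z)\leq n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AHT} L. Ambrosio, S. Honda, D. Tewodrose, \emph{Short-time behavior of the heat kernel and Weyl's law on ${\rm RCD}^*(K,N)$ spaces}, Ann. Global Anal. Geom. 53 (2018).
\bibitem{AT} L. Ambrosio, D. Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014).
\bibitem{BG} R. Berman, H. Guenancia, \emph{K\"ahler-Einstein metrics on stable varieties and log canonical pairs}, Geom. Funct. Anal. 24 (2014).
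\bibitem{BL} C. B\"ohm, R. Lafuente, \emph{Non-compact Einstein manifolds with symmetry}, J. Amer. Math. Soc. 36 (2023).
\bibitem{BFJ} S. Boucksom, C. Favre, M. Jonsson, \emph{A refinement of Izumi's theorem}, in Valuation theory in interaction, EMS, 2014.
\bibitem{BS} E. Bru\`e, D. Semola, \emph{Constancy of the dimension for ${\rm RCD}(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math. 73 (2020).
\bibitem{CS} L. Chen, Z. Sha, \emph{Complete K\"ahler-Einstein cusps over Ricci-flat manifolds}, arXiv:2612.48099.
\bibitem{CK} B. Chow, R. Koirala, \emph{The Fisher metric of the Ricci flow heat kernel}, arXiv:2608.14478.
\bibitem{DFS} V. Datar, X. Fu, J. Song, \emph{K\"ahler-Einstein metrics near an isolated log-canonical singularity}, J. Reine Angew. Math. 797 (2023).
\bibitem{DGG} E. Di Nezza, V. Guedj, H. Guenancia, \emph{Families of singular K\"ahler-Einstein metrics}, J. Eur. Math. Soc. 25 (2023), and corrigendum.
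\bibitem{DMV} T.-C. Dinh, G. Marinescu, D.-V. Vu, \emph{Moser-Trudinger inequalities and complex Monge-Amp\`ere equation}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 24 (2023).
\bibitem{FHJ} X. Fu, H.-J. Hein, X. Jiang, \emph{Asymptotics of K\"ahler-Einstein metrics on complex hyperbolic cusps}, Calc. Var. Partial Differential Equations 63 (2024).
\bibitem{FS} X. Fu, J. Song, \emph{Twisted K\"ahler-Einstein metrics and orbifold fundamental groups for log canonical pairs}, arXiv:2612.04996.
\bibitem{Gi} N. Gigli, \emph{Nonsmooth differential geometry}, Mem. Amer. Math. Soc. 251 (2018).
\bibitem{GSS} B. Guo, J. Song, J. Sturm, \emph{Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.
\bibitem{Ha} T. Hattori, \emph{Asymptotic geometry of arithmetic quotients of symmetric spaces}, Math. Z. 222 (1996).
\bibitem{JM} L. Ji, R. MacPherson, \emph{Geometry of compactifications of locally symmetric spaces}, Ann. Inst. Fourier 52 (2002).
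\bibitem{Ji} R. Jiang, \emph{Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. 266 (2014).
\bibitem{JLZ} R. Jiang, H. Li, H. Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. 44 (2016).
\bibitem{KW} V. Kapovitch, B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.
\bibitem{Kb} R. Kobayashi, \emph{K\"ahler-Einstein metric on an open algebraic manifold}, Osaka J. Math. 21 (1984).
\bibitem{Kr} R. Koirala, \emph{Volume growth under positive intermediate curvature and a Ricci lower bound}, arXiv:2608.17977.
\bibitem{Ko} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem{NT} G. La Nave, G. Tian, \emph{A continuity method to construct canonical metrics}, Math. Ann. 365 (2016).
\bibitem{Le} E. Leuzinger, \emph{Tits geometry, arithmetic groups, and the proof of a conjecture of Siegel}, J. Lie Theory 14 (2004).
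\bibitem{Li} Y. Li, \emph{The continuity equation with cusp singularities}, arXiv preprint, 2017.
\bibitem{MN} A. Mondino, A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).
\bibitem{Pr} D. Preiss, \emph{Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. 125 (1987).
\bibitem{Ra} T. Rajala, \emph{Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm}, J. Funct. Anal. 263 (2012).
\bibitem{So} J. Song, \emph{Riemannian geometry of K\"ahler-Einstein currents}, arXiv:1404.0445.
\bibitem{So2} J. Song, \emph{Degeneration of K\"ahler-Einstein manifolds of negative scalar curvature}, arXiv:1706.01518.
\bibitem{Ta} R. Tang, \emph{$L^\infty$-estimates of K\"ahler-Einstein potentials on stable varieties}, arXiv:2606.24481.
\bibitem{Te} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in Nonarchimedean and tropical geometry, Springer, 2016.
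\bibitem{TY} G. Tian, S.-T. Yau, \emph{Existence of K\"ahler-Einstein metrics on complete K\"ahler manifolds and their applications to algebraic geometry}, in Mathematical aspects of string theory, World Scientific, 1987.
\end{thebibliography}

\end{document}
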